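\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\inhib}{inhib}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Tight Local Analysis of Parallel Randomized Greedy MIS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how long an individual vertex has to wait in the \emph{parallel randomized greedy MIS} algorithm.

Fischer and Noever [SODA'18] proved that this algorithm finishes on every $n$-node graph in $O(\log n)$ rounds with high probability. Mitrovi\'c and Sheu [2026] extended their bound to the depth of the recursive version of the algorithm.

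We show that in a graph of maximum degree $\Delta$, of any size, each vertex is decided after $O(\log\Delta+\log\frac1\eps)$ rounds with probability at least $1-\eps$. Our precise bound is tight for all $\Delta$ and $\eps$. It implies that the worst-case round complexity for the whole graph is
\[
\Theta\left(\frac{\log n}{\log(2+\log_\Delta n)}\right),
\]
which is $o(\log n)$ whenever $\Delta=n^{o(1)}$. The same upper bounds hold for the recursion depth. We also prove that the recursive algorithm makes $\Delta^{O(1)}$ calls in expectation from \emph{every} vertex of \emph{every} graph. This answers a question of Nguyen and Onak [FOCS'08], which had been resolved only for trees.
\end{abstract}

\section{Introduction and Related Work}

The simplest way to find a Maximal Independent Set (MIS) is to scan the vertices in some order and accept each one that has no accepted neighbor. When the order is uniformly random, this sequential procedure has two well-studied implementations with the same output.

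In the \emph{parallel randomized greedy MIS} algorithm, a round accepts every remaining vertex that precedes all of its remaining neighbors, and then deletes the accepted vertices and their neighbors. It differs from the algorithms of Luby \cite{Lub86} and of Alon, Babai, and Itai \cite{ABI86} in that the randomness is never refreshed. It was first analyzed on random graphs \cite{CRT89,CF90,CFK92}. For arbitrary $n$-node graphs of maximum degree $\Delta$, Blelloch, Fineman, and Shun \cite{BFS12} showed that $O(\log\Delta\cdot\log n)$ rounds suffice w.h.p.\footnote{This stands for \emph{with high probability}: the failure probability is at most $n^{-c}$ for an arbitrary fixed $c$.} Fischer and Noever \cite{FN18} improved this to $O(\log n)$, which is optimal as a function of $n$ alone.

Their theorem concerns the slowest vertex of the graph. It leaves open how long a given vertex waits, and whether a bound on the degree helps. (Simply counting increasing paths gives $o(\log n)$ rounds only for $\Delta=o(\log n)$.) The benchmark for the first question is an algorithm of Ghaffari \cite{Gha16}, which adapts its marking probabilities over time and decides each vertex $v$ within $O(\log\deg(v)+\log\frac1\eps)$ rounds with probability $1-\eps$.

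The \emph{recursive randomized greedy MIS} algorithm, proposed by Nguyen and Onak \cite{NO08}, decides a single vertex $v$. It calls itself on the neighbors preceding $v$, earliest first, and rejects $v$ as soon as one of them is accepted. If none is, it accepts $v$. Nguyen and Onak bounded the expected number of calls by $2^{O(\Delta)}$, and suggested that the truth might be quasi-polynomial. Yoshida, Yamamoto, and Ito \cite{YYI09} obtained $O(\Delta)$ for a \emph{uniformly random} starting vertex; see \cite{DMM26} for a simpler proof. A fixed starting vertex can need $\Delta^{2-o(1)}$ calls \cite{KMNT20}. Very recently, Dalirrooyfard, Makarychev, Mitrovi\'c, and Ramachandran \cite{DMMR26} proved a bound of $\Delta^{O(1)}$ for every vertex of a \emph{tree}, and Mitrovi\'c and Sheu \cite{MS26} proved that the recursion depth is $O(\log n)$ w.h.p.\ in every graph. These two papers and \cite{FN18} are the closest to ours.

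\subsection{Our Results}

Throughout, $\Delta\ge2$ is an integer upper bound on the degrees, $0<\eps\le\frac12$, and
\[
T(\Delta,K):=\frac{\log K}{\log(2+\log_\Delta K)} .
\]

\begin{theorem}\label{thm:main}
For every graph and every vertex $v$, the parallel randomized greedy MIS algorithm removes $v$ within $O(T(\Delta,\Delta/\eps))\le O(\log\Delta+\log\frac1\eps)$ rounds with probability at least $1-\eps$. On a graph with $n\ge\Delta$ nodes, it terminates in $O(T(\Delta,n))$ rounds w.h.p.
\end{theorem}

The second statement contains the theorem of Fischer and Noever, and improves it for all $\Delta=n^{o(1)}$. For example, it gives $O(\log n/\log\log n)$ rounds for all $\Delta\le2^{\log^{0.99}n}$. In Appendix~\ref{app:lower} we show that both statements are tight over the whole range of their parameters. The same analysis handles the recursive algorithm.

\begin{theorem}\label{thm:recursive}
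For every graph and every starting vertex, the recursive randomized greedy MIS algorithm makes $\Delta^{O(1)}$ calls in expectation, even without memoization. With probability at least $1-\eps$, its recursion depth is $O(T(\Delta,\Delta/\eps))$ and it visits at most $\Delta^{O(1)}\log\frac1\eps$ distinct vertices.
\end{theorem}

This extends the main result of \cite{DMMR26} from trees to all graphs, and strengthens that of \cite{MS26}. Our exponent of $\Delta$ is a large absolute constant, which we have not tried to optimize. Section~\ref{sec:cor} lists consequences for local computation, matching, coloring, and correlation clustering.

\subsection{Overview of Our Method}

Give each vertex a uniform rank in $[0,1)$ and regard ranks as times. A vertex with $d$ surviving neighbors is eliminated at rate about $d$, so degrees at time $t$ are typically $O(1/t)$. This observation underlies \cite{BFS12}. Fischer and Noever use it along a single path: they expose the vertices of the path ahead of time, starting from the earliest, and charge each for surviving an earlier part of the order. The counting arguments of \cite{YYI09,DMM24} also fix the early end of a path.

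All these arguments finish by summing over the possible early ends. For paths that lead to one prescribed vertex $v$, there are far too many of them. It would suffice to sum over the early ends that $v$ actually examines. However, whether a vertex is examined depends on the whole graph, and might be correlated with the presence of long paths. We resolve this with three ideas.

\begin{enumerate}[(i)]
\item We enlarge the recursion from $v$ by sprinkling \emph{ghost marks} on the vertices. They have no effect on the MIS, but the recursion follows them as if they were ranks.
\item If the enlarged recursion learns anything that matters for the survival of a piece of a path, then ghost marks can lead it along that piece to its early end. This lets us remove pieces from the late end of a path while keeping the condition that the last vertex is examined.
\item The enlarged recursion examines only $\Delta^{O(1)}$ vertices. To see this, we treat all explored vertices that are alive at a given time as one connected set, and take a union bound over such sets.
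\end{enumerate}

Several ingredients have precedents. Inhibitors and the early exposure of path vertices come from \cite{FN18}. On trees, \cite{DMMR26} classifies paths by the dyadic intervals of their ranks, gains a factorial from the order within each interval, and lowers a time threshold to pay for large branching. We use analogues of all three devices. Counting connected sets through disjoint percolation events is the classical way to count lattice animals \cite{Kes82}.

\paragraph{Proof Outline} We bound the waiting time of $v$ by the length of the longest query path ending at $v$. We cut such a path into $O(\log\Delta)$ blocks according to rank, and remove the blocks one by one using (ii). A block of $\ell$ vertices contributes a factor of $O(1)^\ell/\sqrt{\ell!}$, apart from terms that telescope. In the end a single edge at an examined vertex remains, and (iii) bounds the number of those.

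\subsection{Notation}

We write $\log$ for $\log_2$. For $U\subseteq V$, the set $N[U]$ consists of $U$ and all its neighbors, and $N[x]:=N[\{x\}]$. A vertex set is \emph{connected} if it induces a connected subgraph.

The order is generated by independent uniform \emph{ranks} $\pi(x)\in[0,1)$, which we assume to be distinct, and $V^*$ is the resulting MIS. The \emph{death time} of $x$ is
\[
\delta(x):=\min\{\pi(u): u\in N[x]\cap V^*\}.
\]
If $x\in V^*$, then $\delta(x)=\pi(x)$. Otherwise $\delta(x)<\pi(x)$, and the neighbor attaining the minimum is the \emph{inhibitor} $\inhib(x)$. The vertices in $A_t:=\{x:\delta(x)\ge t\}$ are \emph{alive} at time $t$. Let $\F_t$ be the $\sigma$-field generated by the values $\min\{\pi(x),t\}$, $x\in V$. It determines $A_t$. Given $\F_t$, the ranks of the vertices in $A_t$ are independent and uniform on $[t,1)$.

Let $J:=\lceil\log\Delta\rceil$ and $\tau_j:=2^{j-J}$. Put $t_0:=0$ and $t_j:=\tau_j$ for $1\le j\le J$. For $0\le j<J$, \emph{window} $j$ is the interval $[t_j,t_{j+1})$. Its length is at most $2\tau_j$, and $t_j\le\tau_j\le\frac12$. Note that $\tau_0\le1/\Delta$. Finally, $g_j:=t_{\max\{j-1,0\}}$ is the start of the preceding window.

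\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:recursive}: Upper Bound}

The vertex $v$ is fixed for this entire section.

\subsection{Framework}

\paragraph{Query Path} A recursive call on $x$ calls a neighbor $y$ exactly if $\pi(y)\le\delta(x)$.

\begin{definition}
A \emph{query path} of length $k$ is a path $(y_1,\dots,y_{k+1})$ in $G$ with $\pi(y_i)\le\delta(y_{i+1})$ for all $i\le k$. We let $Q_k$ be the number of query paths of length $k$ with $y_{k+1}=v$.
\end{definition}

Ranks increase along a query path, and $Q_k$ is the number of calls at depth $k$ of the recursion from $v$.

\paragraph{Connection to the Parallel Algorithm} Query paths also control the number of rounds.

\begin{lemma}\label{lem:rounds}
If $v$ is still present after $k$ rounds, then $Q_k\ge1$.
\end{lemma}
\begin{proof}
Let $D(x)$ be the maximum length of a query path ending at $x$. We show by induction on the rank that $x$ is gone after round $D(x)+1$. Each neighbor $y$ called by $x$ has $D(y)<D(x)$, so it is gone after round $D(x)$. If $x\in V^*$, this covers all neighbors of smaller rank, so $x$ is accepted by round $D(x)+1$. If $x\notin V^*$, it covers $\inhib(x)$. The parallel algorithm outputs $V^*$, so $\inhib(x)$ was accepted, and $x$ is gone too. Thus the hypothesis gives $D(v)\ge k$, and we take the last $k$ edges of a longest query path.
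\end{proof}

\paragraph{Ghost Marks} Let $m\ge1$ be an integer. Independently for every vertex $x$ and every window $j$, and independently of the ranks, give $x$ a \emph{ghost mark} at time $t_j$ with probability $\tau_j/m$. The \emph{marks} of $x$ are its rank and the times of its ghost marks.

\begin{definition}\label{def:requests}
The set of \emph{requests} is the smallest subset of $V\times[0,1]$ that contains $(v,1)$ and obeys the following rule: if $(x,a)$ is a request, $y\in N[x]$, and $b\le\min\{a,\delta(x)\}$ is a mark of $y$, then $(y,b)$ is a request. Let $R$ be the set of vertices that occur in requests, and let
\[
\sigma(y):=\max\big\{\min\{a,\delta(x)\} : (x,a)\text{ is a request and }y\in N[x]\big\},
\]
with $\max\emptyset=-\infty$.
\end{definition}

One should think of $\sigma(y)$ as the time up to which $y$ is examined. Every mark $b\le\sigma(y)$ of $y$ yields a request $(y,b)$. By induction along the recursion, every vertex $x$ visited by the recursive algorithm has a request $(x,a)$ with $a\ge\pi(x)$, and so belongs to $R$.

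\paragraph{Changing the Configuration} A \emph{configuration} is a choice of ranks and ghost marks. For the sake of comparison we also allow the rank $\infty$. A vertex of rank $\infty$ is never accepted, and $\delta(x)=\infty$ if $N[x]\cap V^*=\emptyset$. We need two deterministic facts. The first says that unexamined marks do not affect what is examined.

\begin{lemma}\label{lem:stable}
Let $\omega,\omega'$ be configurations, with associated functions $\sigma,\sigma'$. Suppose that every vertex $y$ has the same ghost marks in $[0,\sigma(y)]$ in both, and that its rank is either the same in both or larger than $\sigma(y)$ in both. Then $\sigma'=\sigma$.
\end{lemma}
\begin{proof}
We claim that $\min\{a,\delta(x)\}=\min\{a,\delta'(x)\}$ for every request $(x,a)$ of $\omega$. Otherwise, take a counterexample for which $c:=\min\{\delta(x),\delta'(x)\}$ is smallest. Then $c<a$ and $\delta(x)\ne\delta'(x)$. In one of the configurations, some $u\in N[x]$ of rank $c$ is accepted. As $\sigma(u)\ge c$, the rank of $u$ is $c$ in both, and $(u,c)$ is a request of $\omega$. Since $\delta(x)\ne\delta'(x)$, the vertex $u$ is rejected in the other configuration. So one of $\delta(u),\delta'(u)$ equals $c$ and the other is smaller. This makes $(u,c)$ a smaller counterexample, a contradiction.

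By the claim, the rule of Definition~\ref{def:requests}, applied to a request of $\omega$, inspects the same intervals and finds the same marks in both configurations. Hence the two sets of requests coincide, and $\sigma'=\sigma$.
\end{proof}

\begin{lemma}\label{lem:blank}
Let $Y\subseteq N[U]$, and let $A^0_t$ be the set of vertices alive at time $t$ after the ranks of $Y$ are changed to $\infty$. If $U\subseteq A_t$, then $A_t=A^0_t$. In particular, all vertices of $Y\cap A_t^0$ then have rank at least $t$.
\end{lemma}
\begin{proof}
If $U\subseteq A_t$, then all vertices of $Y$ with rank below $t$ are rejected. Skipping rejected vertices changes no other decision, so the same vertices are accepted before time $t$.
\end{proof}

\subsection{Proof Outline}

Our upper bounds on rounds, depth, and number of calls all come from one estimate.

\begin{theorem}\label{thm:paths}
There is an absolute constant $C$ such that, for all $k\ge1$,
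\[
\E[Q_k]\le\Delta^C\left(\frac{C\log\Delta}{k}\right)^{k/2}.
\]
\end{theorem}

Its proof rests on two lemmas. The first bounds the number of ways to continue a path from a vertex $z$ through alive vertices. What matters is the last factor in the bound: if we count only continuations that are examined, we gain the probability that $z$ is examined.

\begin{lemma}\label{lem:continue}
There is an absolute constant $C_0\ge1$ with the following property, for every $m\ge1$. Fix a window $j$, a set $P\subseteq V$, a vertex $z\in P$, and $r\ge1$. Call $S\subseteq V\setminus P$ an \emph{extension} if $|S|=r$ and $S\cup\{z\}$ is connected. For each extension $S$, let $\mathcal E_S$ be an event that depends only on the ranks of $S$ and has probability at most $\mu$. Let $X$ be the number of extensions $S$ such that
\[
\mathcal E_S\text{ occurs},\qquad S\cup\{z\}\subseteq A_{t_j},\qquad \sigma(x)\ge g_j\text{ for some }x\in S.
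\]
Then, writing $\pi|_P$ for the ranks of the vertices in $P$,
\[
\E\big[X\mid\F_{g_j},\pi|_P\big]\le\mu\left(\frac{C_0m}{\tau_j}\right)^r\Pr\big[\sigma(z)\ge g_j\mid\F_{g_j},\pi|_P\big].
\]
\end{lemma}

\begin{lemma}\label{lem:size}
If $m$ is a sufficiently large absolute constant, then $\E|R|\le\Delta^{O(1)}$, and $|R|\le\Delta^{O(1)}\log\frac1\eps$ with probability at least $1-\eps$.
\end{lemma}

We prove these lemmas in Sections~\ref{sec:continue} and~\ref{sec:size}.

\subsection{Proofs of Theorems~\ref{thm:paths}, \ref{thm:main}, and~\ref{thm:recursive}}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Fix $m$ as in Lemma~\ref{lem:size}. Since $Q_1\le\Delta$, we may assume that $k=L+1$ with $L\ge1$. The \emph{profile} of a query path $(y_1,\dots,y_{L+2})$ is the sequence $j_1\le\dots\le j_{L+2}$ of windows containing its ranks. We first count the query paths that end at $v$ and have a fixed profile.

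For each window $j$, let
\[
I_j:=\{i\le L: j_i=j\},\qquad \ell_j:=|I_j|,\qquad q_j:=\max\Big\{0,\Big\lfloor\frac{\ell_j-3}{2}\Big\rfloor\Big\},\qquad \kappa_j:=\prod_{i\in I_j}2^{j_{i+2}-j_i}.
\]
The exponents telescope, so $\prod_j\kappa_j\le4^J$. Call window $j$ \emph{occupied} if $\ell_j>0$.

\paragraph{Cutting a Path into Blocks} For an occupied window $j$, call a vertex set $S$ \emph{$j$-admissible} if it satisfies the following two conditions.
\begin{enumerate}[(1)]
\item We have $\ell_j\le|S|\le2\ell_j$. The multiset of windows containing the ranks of $S$ consists of $j_{i+2}$ for $i\in I_j$, together with $|S|-\ell_j$ further copies of $j$.
\item There are distinct vertices $u_1,w_1,\dots,u_{q_j},w_{q_j}\in S$ such that each $u_h$ immediately precedes $w_h$ in the rank order of $S$, is adjacent to $w_h$, and is not adjacent to any $w_{h'}$ with $h'>h$.
\end{enumerate}

Consider a query path with our profile, and write $I_j=\{a,\dots,b\}$. Its \emph{block} in window $j$ is
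\[
S_j:=\{y_{a+2},\dots,y_{b+2}\}\cup\{\inhib(y_i): a+3\le i\le b,\ y_i\notin V^*\},
\]
and the \emph{tip} of this block is $y_{b+2}$. Thus $y_{a+1}$ is the tip of the preceding block, or $y_2$ if there is none.

The rank of $\inhib(y_i)$ lies in $[\pi(y_{i-1}),\pi(y_i))$. These intervals are disjoint, so the inhibitors used are distinct, and $\inhib(y_i)$ is either $y_{i-1}$ or off the path. It follows that the blocks are disjoint from each other and from $\{y_1,y_2\}$, and that $S_j$ satisfies (1). The set $S_j\cup\{y_{a+1}\}$ is connected. It lies in $A_{t_j}$, because $\delta(y_i)\ge\pi(y_a)\ge t_j$ for $i>a$, and the inhibitors are MIS vertices with rank in window $j$.

The block also satisfies (2). At least $q_j$ of the vertices $y_{a+3},\dots,y_b$ lie outside the independent set $V^*$. Each such $y_i$ is immediately preceded in $S_j$ by $\inhib(y_i)$. This inhibitor is not adjacent to $y_{i'}$ for $i'>i$, because $\delta(y_{i'})\ge\pi(y_i)$.

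\paragraph{Probability of Admissibility} Fix a set $S$ of size $r$. At most two of the windows prescribed in (1) differ from $j$, so there are at most $r^2$ ways to assign them to the vertices. Hence (1) has probability at most $r^2(2\tau_j)^r\kappa_j$.

In (2), there are at most $3^r$ choices for the two sets $\{u_h\}$ and $\{w_h\}$. The adjacency conditions imply that $G$ has exactly one perfect matching between them: $u_1$ must be matched to $w_1$, then $u_2$ to $w_2$, and so on. So the two sets determine the pairs. Given $q_j$ disjoint ordered pairs, the probability that each appears consecutively in the order is $(r-q_j)!/r!\le1/q_j!$.

Condition (1) depends only on the set of rank values and condition (2) only on the relative order, so they are independent. Therefore
\begin{equation}\label{eq:adm}
\Pr[S\text{ is $j$-admissible}]\le\frac{r^2(6\tau_j)^r\kappa_j}{q_j!}.
\end{equation}

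\paragraph{Removing One Block} For $0\le j\le J$, a \emph{$j$-witness} consists of an ordered edge $(y_1,y_2)$ and, for each occupied window $i<j$, a vertex set $S_i$ with a distinguished tip in $S_i$, such that:
\begin{itemize}
\item the sets $S_i$ are disjoint from each other and from $\{y_1,y_2\}$;
\item each $S_i$ is $i$-admissible;
\item each $S_i$, together with the preceding tip ($y_2$ for the first set), is a connected subset of $A_{t_i}$.
\end{itemize}
If $S_i$ is its last set and $z$ is the tip of $S_i$, the witness is \emph{visible} when $\sigma(z)\ge g_i$. If it has no sets, we put $z:=y_2$ and call it visible when $\sigma(z)\ge0$. Let $W_j$ be the expected number of visible $j$-witnesses.

Only vertices of $N[R]$ have $\sigma\ge0$, so Lemma~\ref{lem:size} gives
\[
W_0\le\Delta(\Delta+1)\E|R|\le\Delta^{O(1)}.
\]
We claim that there is an absolute constant $C_1$ such that, for all windows $j$,
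\begin{equation}\label{eq:step}
W_{j+1}\le\frac{C_1^{\ell_j}\kappa_j}{\sqrt{\ell_j!}}\,W_j .
\end{equation}
If $j$ is not occupied, the two sides are equal. Otherwise, fix an edge, sets, and tips that could form a $j$-witness. Let $P$ be the set of all their vertices, and let $z$ be as above. The event that they do form a $j$-witness is determined by $\F_{g_j}$ and $\pi|_P$, since $t_i\le g_j$ for $i<j$. On this event, $\sigma(z)\ge g_j$ implies that the witness is visible.

For each size $r$, apply Lemma~\ref{lem:continue} with $\mathcal E_S$ the event in \eqref{eq:adm}. Each set counted by $X$ has $r$ possible tips, and this accounts for all visible $(j+1)$-witnesses that extend the fixed one. Taking expectations and summing over the fixed choices, we obtain
\[
W_{j+1}\le\frac{\kappa_j}{q_j!}\sum_{r=\ell_j}^{2\ell_j}r^3(6C_0m)^r\cdot W_j .
\]
Since $2q_j\le\ell_j\le2q_j+4$, we have $\ell_j!\le\ell_j^4\,4^{q_j}(q_j!)^2$. This proves \eqref{eq:step}.

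\paragraph{Summing Over All Profiles} A query path ending at $v$ with our profile yields a $J$-witness. That witness is visible, because its last tip is $v$ and $\sigma(v)\ge\delta(v)$. The sets of a witness contain at most $2L$ vertices in total, and a query path is determined by its vertex set. So at most $4^L$ paths yield the same witness. By \eqref{eq:step}, the expected number of paths with our profile is at most
\[
4^LW_J\le\Delta^{O(1)}(4C_1)^L\prod_j\frac1{\sqrt{\ell_j!}} .
\]
A profile is determined by $\ell_0,\dots,\ell_{J-1}$ and one of at most $J^2$ choices for $(j_{L+1},j_{L+2})$. There are at most $2^{L+J}$ sequences $(\ell_j)$ with sum $L$. The Cauchy--Schwarz inequality and the multinomial theorem give
\[
\sum_{\ell_0+\dots+\ell_{J-1}=L}\ \prod_j\frac1{\sqrt{\ell_j!}}\le\left(2^{L+J}\,\frac{J^L}{L!}\right)^{1/2}.
\]
The theorem follows, because $J^L/L!\le kJ^k/k!\le(2eJ/k)^k$ and $J\le2\log\Delta$.
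\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x:=\log_\Delta(\Delta/\eps)\ge1$ and $k:=\lceil C'\,T(\Delta,\Delta/\eps)\rceil$ for a large constant $C'$. Write $k=y\log\Delta$, so that $y\ge C'x/\log(2+x)$. If $C'$ is large enough, then $y/C\ge\sqrt{2+x}$, and Theorem~\ref{thm:paths} gives
\begin{equation}\label{eq:tail}
\Pr[Q_k\ge1]\le\Delta^{C-\frac y2\log\frac yC}\le\Delta^{C-C'x/4}\le\Delta^{-x}\le\frac\eps2 .
\end{equation}
Lemma~\ref{lem:rounds} now proves the first statement. For the second, take $\eps=n^{-c-1}$ and apply a union bound over the vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recursive}]
With $a:=C\log\Delta$, we have $(a/k)^{k/2}=2^{-k}(4a/k)^{k/2}\le2^{-k}e^{2a}$. Hence the expected number of calls is $1+\sum_{k\ge1}\E[Q_k]\le1+\Delta^Ce^{2a}=\Delta^{O(1)}$. The bound on the depth is \eqref{eq:tail}. All visited vertices lie in $R$, so the last claim follows from Lemma~\ref{lem:size} with $\eps/2$ in place of $\eps$.
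\end{proof}

\subsection{Proof of Lemma~\ref{lem:continue}: Continuing a Visible Path}\label{sec:continue}

\paragraph{Proof Sketch} For each extension $S$ we go back to a time at which its alive neighborhood is not too large. Going back far is needed only if $S$ survived for a while with a large neighborhood, which is unlikely. We then consider the event that the enlarged recursion makes \emph{contact} with $S$. Conditioning on the absence of early ranks near $S$, which survival requires, cannot make contact more likely. On the other hand, if $S$ is covered by ghost marks, then contact leads the recursion to $z$. We arrange for these last events to be disjoint for different $S$.

\paragraph{Formal Proof} Abbreviate $\tau:=\tau_j$, $t:=t_j$, and $g:=g_j$. For an extension $S$ and a time $s$, let
\[
Y_s(S):=\big(N[S\cup\{z\}]\cap A_s\big)\setminus P .
\]
For $k\ge0$, let
\[
s_k:=\frac t2\,(1+2^{-k})\in[g,t],\qquad H_k:=\frac{2r\cdot4^k}{\tau}.
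\]
The \emph{type} of an extension counted by $X$ is the least $k$ with $|Y_{s_k}(S)|\le H_k$. If $j=0$, the type is always $0$, because $|N[S\cup\{z\}]|\le(r+1)\Delta\le H_0$. Let $X_k$ be the number of counted extensions of type $k$.

Fix $k$ and put $s:=s_k$. Until the wrap-up, all probabilities are conditioned on $\F_s$ and $\pi|_P$. This fixes the family $\mathcal S$ of extensions with $S\cup\{z\}\subseteq A_s$ and $|Y_s(S)|\le H_k$. Only members of $\mathcal S$ contribute to $X_k$.

\paragraph{Contact} Fix $S\in\mathcal S$ and let $Y:=Y_s(S)\supseteq S$. Call the ranks of the vertices in $Y$, and their ghost marks at time $g$, the \emph{free marks}. All free marks are at least $g$. Define the contact event
\[
\mathcal C_S:=\{\sigma(x)\ge g\text{ for some }x\in S\}\cup\{\text{some }y\in Y\text{ has a free mark }b\le\sigma(y)\}.
\]
It occurs whenever $S$ is counted by $X$.

Write $\Pr_Y$ for probability conditioned additionally on all ranks outside $Y$ and on the presence or absence of all non-free ghost marks. Under $\Pr_Y$, the ranks of $Y$ are uniform on $[s,1)$, and these ranks and the free ghost marks are mutually independent. Let $\omega^0$ be the configuration obtained by setting the ranks of $Y$ to $\infty$ and deleting the free ghost marks. It is fixed under $\Pr_Y$, and so are its function $\sigma^0$ and its alive sets.

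Replacing $\sigma$ by $\sigma^0$ in the definition of $\mathcal C_S$ does not change the event. Indeed, suppose that for one of the two functions, every free mark exceeds the value of that function at its vertex. Then Lemma~\ref{lem:stable} shows that $\sigma=\sigma^0$. If this holds for neither function, then both versions of the event occur. We are thus in one of two cases under $\Pr_Y$.
\begin{enumerate}[(a)]
\item Some $x\in S$ has $\sigma^0(x)\ge g$. Then $\mathcal C_S$ is certain.
\item No $x\in S$ has $\sigma^0(x)\ge g$. Then $\mathcal C_S=\bigcup_{y\in Y\setminus S}\mathcal D_y$, where $\mathcal D_y$ is the event that $y$ has a free mark $b\le\sigma^0(y)$. The events $\mathcal D_y$ are independent.
\end{enumerate}

\paragraph{Survival Does Not Favor Contact} Let $\beta_0:=1$ and $\beta_k:=\exp(-2^{k-2})$ for $k\ge1$. We claim that
\begin{equation}\label{eq:upper}
{\Pr}_Y[S\text{ is counted by }X_k]\le\mu\,(2\beta_k)^r\,{\Pr}_Y[\mathcal C_S].
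\end{equation}
In both cases, $\mathcal C_S$ is independent of the ranks of $S$. These ranks have densities at most $2$, so $\Pr_Y[\mathcal E_S]\le2^r\mu$. This proves \eqref{eq:upper} for $k=0$.

Now let $k\ge1$. We may assume that $j\ge1$, so $t=\tau$. Put $s':=s_{k-1}$ and $Y':=Y\cap A^0_{s'}$, a fixed set. Let $\mathcal L$ be the event that all ranks in $Y'$ are at least $s'$. If $S$ is counted by $X_k$, then $S\cup\{z\}\subseteq A_{s'}$, so Lemma~\ref{lem:blank} shows that $\mathcal L$ occurs and that $Y'=Y_{s'}(S)$. By the definition of the type, we may therefore assume that $|Y'|>H_{k-1}$. As $s'-s=\tau2^{-k-1}$,
\[
{\Pr}_Y[\mathcal L]=\left(\frac{1-s'}{1-s}\right)^{|Y'|}\le e^{-(s'-s)H_{k-1}}=\beta_k^r .
\]
Conditioning on $\mathcal L$ only makes the ranks in $Y'$ uniform on $[s',1)$. It preserves independence, keeps all densities at most $2$, and does not increase the probability of any $\mathcal D_y$. Hence $\Pr_Y[\mathcal E_S\cap\mathcal C_S\mid\mathcal L]\le2^r\mu\Pr_Y[\mathcal C_S]$, and \eqref{eq:upper} follows.

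\paragraph{Contact Leads to $z$} Let $p:=\tau/(4^{k+1}m)$. A vertex has a ghost mark at time $g$ with probability at least $\tau/(2m)\ge2p$. Using new randomness, color each vertex that has such a mark \emph{red}, independently and with the probability that makes its overall chance of being red equal to $p$. A marked vertex thus becomes red with probability at most $\frac12$. The same coloring is used for all $S$, and it has no effect on $\sigma$.

Let $\mathcal K_S$ be the event that all vertices of $S$ are red and no vertex of $Y\setminus S$ is. It says that $S\cup\{z\}$ is the component of $z$ in the graph induced by $z$ and the red vertices of $A_s\setminus P$. So the events $\mathcal K_S$, $S\in\mathcal S$, are pairwise disjoint. Moreover,
\[
{\Pr}_Y[\mathcal K_S]\ge p^r(1-p)^{H_k}\ge p^re^{-2pH_k}\ge(p/e)^r .
\]
In case (b), the events $\mathcal D_y$ remain independent given $\mathcal K_S$, and
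\[
{\Pr}_Y[\mathcal D_y\mid\mathcal K_S]\ge{\Pr}_Y[\mathcal D_y\text{ and $y$ is not red}]\ge\tfrac12{\Pr}_Y[\mathcal D_y].
\]
Halving the probabilities of independent events at most halves the probability of their union. So in both cases
\begin{equation}\label{eq:lower}
{\Pr}_Y[\mathcal K_S\cap\mathcal C_S]\ge\tfrac12(p/e)^r\,{\Pr}_Y[\mathcal C_S].
\end{equation}

We next show that $\mathcal K_S\cap\mathcal C_S$ implies $\sigma(z)\ge g$. All vertices of $S$ have a ghost mark at $g$, so either form of contact gives a request $(y,b)$ with $y\in Y$ and $b\ge g$. Since $\delta(y)\ge s\ge g$, we have $\sigma\ge g$ on $N[y]$, and this set meets $S\cup\{z\}$. Furthermore, whenever $x\in S$ has $\sigma(x)\ge g$, the pair $(x,g)$ is a request, and $\delta(x)\ge g$ gives $\sigma\ge g$ on $N[x]$. As $S\cup\{z\}$ is connected, the inequality spreads to $z$.

\paragraph{Wrap-Up} Combine \eqref{eq:upper} and \eqref{eq:lower}, and average out the additional conditioning in $\Pr_Y$. Summing over $S\in\mathcal S$ and using disjointness, we get
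\begin{align*}
\E[X_k\mid\F_s,\pi|_P]
&\le2\mu\left(\frac{2e\beta_k}{p}\right)^r\sum_{S\in\mathcal S}\Pr[\mathcal K_S\cap\mathcal C_S\mid\F_s,\pi|_P]\\
&\le\mu\left(\frac{16e\,4^k\beta_k\,m}{\tau}\right)^r\Pr[\sigma(z)\ge g\mid\F_s,\pi|_P].
\end{align*}
Since $g\le s$, the resulting inequality also holds with $\F_g$ in place of $\F_s$. Summing over $k$ proves the lemma with $C_0:=16e\sum_{k\ge0}4^k\beta_k<\infty$. \qed

\subsection{Proof of Lemma~\ref{lem:size}: Size of the Enlarged Recursion}\label{sec:size}

\paragraph{Counting Alive Connected Sets} Let $\mathcal U_{j,r}$ be the family of connected sets $U\subseteq A_{t_j}$ with $v\in U$ and $|U|=r+1$. For $r\ge1$, every such set contains a neighbor $x$ of $v$, and $\sigma(x)\ge\delta(v)\ge t_j$. The family does not depend on ghost marks, so we may apply Lemma~\ref{lem:continue} with $m=1$, $P=\{v\}$, and $\mu=1$. This gives $\E|\mathcal U_{j,r}|\le(C_0/\tau_j)^r$, which also holds for $r=0$. We strengthen it to
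\begin{equation}\label{eq:animals}
\E\sum_{U\in\mathcal U_{j,r}}\exp\left(\frac{\tau_j}{2}\,\big|N[U]\cap A_{t_j}\big|\right)\le e\left(\frac{eC_0}{\tau_j}\right)^r .
\end{equation}
For $j=0$, this holds because the exponent is at most $\frac{(r+1)(\Delta+1)}{2\Delta}\le r+1$.

For $j\ge1$, condition on $\F_{t_{j-1}}$, fix $U\in\mathcal U_{j-1,r}$, and condition further on the ranks outside $Y:=N[U]\cap A_{t_{j-1}}$. In the notation of Lemma~\ref{lem:blank}, this fixes the set $Y\cap A^0_{t_j}$, of size $h$ say. If $U\subseteq A_{t_j}$, then $|N[U]\cap A_{t_j}|=h$ and all $h$ vertices have rank at least $t_j$. The latter has probability at most $e^{-(t_j-t_{j-1})h}\le e^{-\tau_jh/2}$. So $U$ contributes at most $1$ in expectation, and the left side of \eqref{eq:animals} is at most $\E|\mathcal U_{j-1,r}|\le(2C_0/\tau_j)^r$.

\paragraph{Union Bound Over All Clusters} Let $c:=\ln(22eC_0)\ge2$, and fix an integer $m$ with $e^{2c}\le1+m/10$. Divide each window into $m$ half-open \emph{cells} of equal length. Number the cells $0,\dots,M-1$ from left to right, where $M:=mJ$, and let $j(i)$ be the window containing cell $i$.

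An \emph{$i$-cluster} is a connected set $U\subseteq A_{t_{j(i)}}$ containing $v$, together with a labeling $\lambda\colon U\setminus\{v\}\to\{i,\dots,M-1\}$ such that each $x\in U\setminus\{v\}$ has a mark in cell $\lambda(x)$. Its \emph{weight} is
\[
w_i(U,\lambda):=\sum_{x\in U\setminus\{v\}}(\lambda(x)-i+1).
\]
For $0\le d<M-i$, let $n_{i,d}(U)$ be the number of vertices in $N[U]\cap A_{t_{j(i)}}$ with a mark in cell $i+d$. Put $\theta_d:=2c\cdot2^{-d}$ and
\[
Z_{i,d}:=\sum_{i\text{-clusters }(U,\lambda)}\exp\big(\theta_d\,n_{i,d}(U)-c\,w_i(U,\lambda)\big).
\]
We claim that $\E[Z_{i,d}]\le2e$.

Let $j:=j(i)$ and condition on $\F_{t_j}$. The marks of different alive vertices are independent. An alive vertex has a mark in cell $i+a$ with probability at most $5\tau_{j(i+a)}/m\le5\cdot2^a\tau_j/m$, where four fifths of the bound account for its rank and one fifth for a ghost mark. By convexity, $e^{\theta_d}-1\le2^{-d}m/10$. So $e^{\theta_d}-1$ times the probability of a mark in cell $i+d$ is at most $\tau_j/2$.

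For a fixed $U\in\mathcal U_{j,r}$, the expected sum over all labelings factorizes over the vertices of $N[U]\cap A_{t_j}$. A vertex not in $U\setminus\{v\}$ gives a factor of at most $1+\tau_j/2\le e^{\tau_j/2}$. A vertex in $U\setminus\{v\}$ gives at most
\[
\sum_{a\ge0}e^{-c(a+1)}\left(5\cdot2^a\tau_j+\frac{\tau_j}2\right)\le11e^{-c}\tau_j=\frac{\tau_j}{2eC_0}.
\]
By \eqref{eq:animals}, $\E[Z_{i,d}]\le\sum_{r\ge0}e\,2^{-r}=2e$, as claimed.

Let $\Lambda:=\ln\big(e+\sum_{i,d}Z_{i,d}\big)\ge1$. Then $\E[e^\Lambda]\le9M^2$. No term of any $Z_{i,d}$ exceeds $e^\Lambda$, so for all $i$, all $d$, and all $i$-clusters,
\begin{equation}\label{eq:sparse}
n_{i,d}(U)\le2^{d-1}\big(w_i(U,\lambda)+\Lambda\big).
\end{equation}

\paragraph{Growth of the Explored Set} The rest of the argument is deterministic. For $x\in R\setminus\{v\}$, let $\lambda(x)$ be the cell containing the largest $b$ for which $(x,b)$ is a request. Let $U_i$ be the set of vertices $x\in A_{t_{j(i)}}$ that have a request $(x,b)$ with $b$ at least the left endpoint of cell $i$. Note that $U_0=R$.

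If such a request $(x,b)$ is generated by a request $(x',a)$, then $a\ge b$ and $\delta(x')\ge b\ge t_{j(i)}$, so $x'\in U_i$. Tracing requests back to $(v,1)$ shows that $U_i$ is either empty or, with the labeling $\lambda$, an $i$-cluster. Let $B_i$ be its weight, with $B_i:=0$ if it is empty.

For the same reason, every $x\in U_i\setminus\{v\}$ with $\lambda(x)=i+d$ lies in $N[U_{i+d}]$, and so is counted by $n_{i,d}(U_{i+d})$. If there is such an $x$, then $U_{i+d}$ is nonempty and is also an $i$-cluster, of weight at most $(d+1)B_{i+d}$. Hence \eqref{eq:sparse} gives
\[
B_i\le\sum_{d=0}^{M-1-i}(d+1)\,2^{d-1}\big((d+1)B_{i+d}+\Lambda\big).
\]
The term $d=0$ equals $(B_i+\Lambda)/2$. Rearranging, and using $2^d(d+1)^2\le8^d$, we get
\[
B_i+\Lambda\le2\Lambda+\sum_{d=1}^{M-1-i}8^d\,(B_{i+d}+\Lambda).
\]
Downward induction on $i$ yields $B_i+\Lambda\le24^{M-i}\Lambda$, since $\sum_{d\ge1}(8/24)^d=\frac12$. Therefore
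\[
|R|\le B_0+1\le24^{mJ}\Lambda=\Delta^{O(1)}\Lambda .
\]
Finally, $\E[\Lambda]\le\ln(9M^2)$ by Jensen's inequality, and $\Pr[\Lambda>\ln(9M^2/\eps)]\le\eps$ by Markov's inequality. \qed

\section{Corollaries}\label{sec:cor}

\subsection{Local Computation}

A local computation algorithm answers membership queries about one fixed MIS by probing a small part of the graph. Ghaffari \cite{Gha22} gave the first one with $\Delta^{O(1)}\log n$ probes per query, using an algorithm designed for this purpose. Randomized greedy MIS already has this property, although our exponent is large.

\begin{corollary}
Suppose that the ranks are available as shared randomness. Then w.h.p., for all $n$ starting vertices simultaneously, the recursive algorithm reads at most $\Delta^{O(1)}\log n$ distinct adjacency lists.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:recursive} with $\eps=n^{-c-1}$ to each starting vertex.
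\end{proof}

\subsection{Maximal Matching and $(\Delta+1)$-Vertex-Coloring}

As in \cite{FN18}, parallel randomized greedy matching is the MIS algorithm run on the line graph. Parallel randomized greedy coloring is the MIS algorithm run on the Cartesian product of $G$ with a clique on $\Delta+1$ colors, following Luby's reduction \cite{Lub86}.

\begin{corollary}
With probability at least $1-\eps$, these algorithms decide any given edge, respectively color any given vertex, within $O(T(\Delta,\Delta/\eps))$ rounds. On graphs with $n\ge\Delta$ nodes, both terminate in $O(T(\Delta,n))$ rounds w.h.p.
\end{corollary}
\begin{proof}
Both auxiliary graphs have maximum degree at most $2\Delta$ and $O(n^2)$ vertices, so Theorem~\ref{thm:main} applies. For coloring, take a union bound over the $\Delta+1$ copies of the given vertex.
\end{proof}

\subsection{Correlation Clustering}

The Pivot algorithm of Ailon, Charikar, and Newman \cite{ACN08} computes the randomized greedy MIS of the graph of positive edges, and places every other vertex in the cluster of its inhibitor. They proved that, on complete signed graphs, its expected number of disagreements is at most three times the optimum.

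\begin{corollary}
If the positive edges form a graph of maximum degree at most $\Delta$, then any given vertex learns its Pivot cluster within $O(T(\Delta,\Delta/\eps))$ rounds of the \emph{LOCAL} model on that graph, with probability at least $1-\eps$.
\end{corollary}
\begin{proof}
The cluster of $v$ is known once all of $N[v]$ is decided. Apply Theorem~\ref{thm:main} with failure probability $\eps/(\Delta+1)$ to each of these vertices.
\end{proof}

\appendix
\section{Lower Bound}\label{app:lower}

We adapt the chain of cliques from \cite{FN18}, where it is attributed to Ghaffari. The main change is that each clique size is repeated several times.

\begin{lemma}
For all $\Delta\ge2$ and $0<\eps\le\frac12$, some graph of maximum degree at most $\Delta$ has a vertex whose removal takes $\Omega(T(\Delta,\Delta/\eps))$ rounds with probability at least $\eps$. For all $n\ge\Delta$, some $n$-node graph of maximum degree at most $\Delta$ requires $\Omega(T(\Delta,n))$ rounds w.h.p.
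\end{lemma}

\begin{proof}
An \emph{$(h,b,f)$-chain} is a sequence of $hb$ cliques, called layers, in which consecutive layers are completely joined. The first $b$ layers have size $2^{h-1}f$, the next $b$ have size $2^{h-2}f$, and so on down to $f$. The degrees are less than $3\cdot2^{h-1}f$.

Call the chain \emph{sorted} if the minimum ranks of its layers increase from first to last. Each layer makes up at least a $\frac1{2b}$ fraction of the union of itself and all later layers. So it holds the minimum of that union with probability at least $\frac1{2b}$, independently of the relative order within the later layers. Hence the chain is sorted with probability at least $(2b)^{-hb}$. In a sorted chain, each round accepts only the minimum of the first remaining layer. The last layer is therefore removed in round $\lceil hb/2\rceil$.

Given $K\ge\max\{2,\Delta^{1/3}\}$, take $f:=1$ and
\[
h:=\min\big\{\lfloor\log(2(\Delta+1)/3)\rfloor,\ \lfloor\log K\rfloor\big\}\ge1,
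\]
and let $b\ge1$ be the largest integer with $(2b)^{hb}\le K$. This chain has degrees at most $\Delta$, has at most $b2^h\le K$ vertices, and is sorted with probability at least $1/K$. Moreover, $h=\Theta(\log\Delta)$ and $b=\Theta(x/\log(2+x))$ for $x:=(\log K)/h$. Thus $hb=\Omega(T(\Delta,K))$.

\paragraph{The Whole Graph} We may assume that $n\ge8$. Take $K:=n^{1/3}$ and $\lfloor n^{2/3}\rfloor$ disjoint copies of the chain, and pad with isolated vertices. With probability $1-\exp(-\Omega(n^{1/3}))$, some copy is sorted.

\paragraph{One Vertex, $\eps\le1/\Delta$} Take $K:=1/\eps$ and any vertex of the last layer. Here $T(\Delta,K)=\Theta(T(\Delta,\Delta/\eps))$.

\paragraph{One Vertex, $\eps>1/\Delta$} Now $T(\Delta,\Delta/\eps)=\Theta(\log\Delta)$, and we may assume that $\Delta\ge2^{10}$. Let $h:=\lfloor(\log\Delta-8)/2\rfloor$ and take $2^{h+4}$ disjoint $(h,1,2^{h+7})$-chains. Give each chain a \emph{connector}: a new vertex adjacent to its last two layers (to its only layer if $h=1$). Join a new vertex $v$ to all connectors. All degrees are at most $2^{2h+8}\le\Delta$.

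With probability at least $1-\frac14-\frac18-e^{-4}>\frac12$, the following three events occur together:
\begin{itemize}
\item $\pi(v)>\frac14$;
\item every connector has larger rank than the minimum of the last layer of its chain;
\item some chain is sorted and has a connector of rank below $\frac14$.
\end{itemize}
In that case no connector is ever accepted, since it is removed no later than the minimum of its last layer. So $v$ leaves the graph only by being accepted, and must first wait for the connector from the third event. That connector does not delay its sorted chain, and is removed in round $\lceil h/2\rceil=\Omega(\log\Delta)$.
\end{proof}

\end{document}
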